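# Scale-free unique continuation uniformly in the energy, eigenvalue lifting and control of Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W\subset\mathbb R^d$ contain a ball of radius $\delta$ in every unit cube. We prove that a function with spectral support in $[E,E+w]$ with respect to the Laplacian has a fixed fraction of its mass in $W$. The fraction is explicit and independent of $E$, of the volume and of the positions of the balls. The same argument shows that the Schrödinger equation is exactly controllable from $W$ in every time $T$, at cost $e^{C/T}$. Neither periodicity nor a geometric control condition is assumed. With non-explicit constants, both results extend to analytic potentials and smooth almost periodic potentials in all dimensions, and to all potentials with bounded derivatives in the plane. For general bounded potentials they are false. As applications we obtain eigenvalue lifting uniformly over the whole spectrum, a Wegner estimate with polynomial growth in the energy, and polynomial decay of damped waves.

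## 1 Introduction

This paper removes the energy from the scale-free unique continuation principle. Nakić, Täufer, Tautenhahn and Veselić [NTTV] showed that

$$\|f\|_{L^2(W_\delta(L))}^2\ge \delta^{N(1+\|V\|_\infty^{2/3}+\sqrt b)}\|f\|^2,\qquad f\in\operatorname{Ran}\chi_{(-\infty,b]}(H_L). \tag{1.1}$$

Here $H_L=-\Delta+V$ acts on a cube of side $L$, and $W_\delta(L)$ consists of one arbitrarily placed $\delta$-ball in each unit cell. Earlier versions are due to Rojas-Molina and Veselić [RV] and Klein [Kl].

For the full interval $(-\infty,b]$ the term $\sqrt b$ is necessary [JL]. Applications in spectral theory, however, mostly involve single eigenfunctions or short intervals, and for these (1.1) still deteriorates exponentially with the energy. This raises the question whether the constant can depend on the *length* of the interval rather than on its position; see [TTV, EV]. Täufer [T1] showed that for $d\ge2$ such a constant cannot be a fixed power of $\delta$. We show that it exists for the Laplacian and for three classes of potentials, and that it does not exist for all bounded potentials.

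The question is closely tied to the observability of the Schrödinger equation. On a flat torus every open set is observable, by Jaffard [J] and Komornik [Ko]. Potentials were added in [BZ, BBZ, AM], and rough data are studied in [BZh]. Periodic subsets of $\mathbb R^d$ are treated in [W, T2, LM]. These works rely on the arithmetic of a lattice.

Without periodicity, the observable subsets of the line are the thick sets [HWW, MP]. In higher dimensions, sufficient conditions of a dynamical nature are given in [GK]. To my knowledge it was open for $d\ge2$, even for $V=0$, whether one ball in each unit cube suffices. We prove that it does, in every time.

The proof rests on two observations. First, the $L^2$ norm is the average, over all translations of phase space, of a norm so weak that it sees essentially one wave packet. The hypothesis on $W$ survives in every moving frame. It is therefore enough to prove one estimate in weak norms, uniformly over the frames.

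Second, in each frame some fixed ball lies in the observation set for a positive fraction of the time. Since $-\Delta$ is semibounded, smallness on that ball can be continued analytically to the heat flow.

Continuation in time is an old tool for qualitative uniqueness [Ma]. Passing to weak limits of translates goes back to Beurling's sampling theory; see [GOR] for a phase space version. The compactness–uniqueness scheme of §3.5 is standard in control theory.

Two natural cases are not settled here: arbitrary smooth potentials for $d\ge3$, and thick sets that are merely measurable.

The results are stated in §2. The main estimates are proved in §3, the spectral applications in §4 and the applications to control in §5. The appendix contains the counterexample.

## 2 Results

### 2.1 Unique continuation and eigenvalue lifting

Let $X$ be $\mathbb R^d$ or a torus $\mathbb R^d/\ell\mathbb Z^d$ with $\ell>0$. Functions and sets on a torus are identified with their periodic lifts. We consider $H=-\Delta+V$ on $L^2(X)$ with real bounded $V$, and write $\|f\|$ and $\|f\|_W$ for the $L^2$ norms over $X$ and over $W\subset X$. We denote by $C_b^\infty$ the smooth functions all of whose derivatives are bounded.

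**Definition 2.1.** Let $0<\delta\le R/2$. A measurable set $W\subset\mathbb R^d$ is *$(R,\delta)$-dense* if every ball of radius $R$ contains a ball of radius $\delta$ that lies in $W$. We put
$$\kappa=(R/\delta)^d\log(R/\delta).$$

**Theorem 2.2.** There is $N=N(d)$ such that for every $X$, every $(R,\delta)$-dense $W$, all $E\in\mathbb R$, $w\ge0$ and all $f\in\operatorname{Ran}\chi_{[E,E+w]}(-\Delta)$,
$$\|f\|_W^2\ge e^{-N\kappa(1+R\sqrt w)}\|f\|^2 .$$

The order $\sqrt w$ is optimal already for $E=0$ [JL].

**Definition 2.3.** A family $\mathcal V$ of real potentials in $C_b^\infty(\mathbb R^d)$ is *admissible* if one of the following holds.

- **(A)** $d=2$, and $\sup_{V\in\mathcal V}\|\partial^\alpha V\|_\infty<\infty$ for each $\alpha$.
- **(B)** $\mathcal V=\{V\}$, where $V$ is a uniform limit of trigonometric polynomials with arbitrary real frequencies. This includes periodic $V$.
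- **(C)** There is $M_0$ with $\|\partial^\alpha V\|_\infty\le M_0^{|\alpha|+1}\alpha!$ for all $V\in\mathcal V$ and all $\alpha$.

**Theorem 2.4.** Let $\mathcal V$ be admissible and $w\ge0$. There is $c=c(\mathcal V,R,\delta,w)>0$ such that for every $X$, every $V\in\mathcal V$ defined on $X$, every $(R,\delta)$-dense $W$, all $E\in\mathbb R$ and all $f\in\operatorname{Ran}\chi_{[E,E+w]}(H)$,
$$\|f\|_W^2\ge c\|f\|^2 .$$

We now pass to the setting of [NTTV]. Let $\Lambda_L=(-L/2,L/2)^d$ with $L\in\mathbb N$, let $\delta<1/2$, and choose $z_j$ with $B(z_j,\delta)\subset\Lambda_1+j$ for $j\in\mathbb Z^d$. Put
$$J_L=\{j:\Lambda_1+j\subset\Lambda_L\},\qquad W_\delta(L)=\bigcup_{j\in J_L}B(z_j,\delta).$$
Let $H_L=-\Delta+V$ on $\Lambda_L$ have Dirichlet, Neumann or periodic boundary conditions. We write $V\in\mathcal V$ if the extension of $V$ to $\mathbb R^d$ belongs to $\mathcal V$. The extension is periodic for periodic boundary conditions, and by even reflections otherwise.

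**Corollary 2.5.** Theorems 2.2 and 2.4 hold for $H_L$ and $W_\delta(L)$ with $R=2\sqrt d$. In particular, the constants do not depend on $E$, $L$ or the points $z_j$.

Some restriction on the potential is needed.

**Theorem 2.6.** Let $d\ge2$, $\delta<1/2$ and $W=\bigcup_{j\in\mathbb Z^d}B(j,\delta)$.

1. There are real potentials $V_k$ on $\mathbb R^d/\mathbb Z^d$, $k\in2\pi\mathbb N$, with $\sup_k\|V_k\|_\infty<\infty$ and the following property. For every $w>0$ and all large $k$ there is $f\ne0$ in $\operatorname{Ran}\chi_{[k^2-w,k^2+w]}(-\Delta+V_k)$ with $\|f\|_W\le C_wk^{-1}\|f\|$.
2. There is a single bounded real $V$ on $\mathbb R^d$ for which the conclusion of Theorem 2.4 fails for every $w>0$, and (2.1) below fails for every $T$.

Let $\lambda_i(\cdot)$ denote the eigenvalues in increasing order, counted with multiplicity.

**Corollary 2.7 (Eigenvalue lifting).** Let $\mathcal V$ be admissible. There is $c=c(\mathcal V,\delta)>0$ such that for all $L$, all $V\in\mathcal V$, all $\alpha>0$, all bounded $V'\ge\alpha\chi_{W_\delta(L)}$ and all $i\in\mathbb N$,
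$$\lambda_i(H_L+V')\ge\lambda_i(H_L)+c\,\frac{\alpha}{1+\alpha}.$$

### 2.2 Application to random Schrödinger operators

Fix $K\ge1$. For $j\in J_L$ let $q_j$ be a $K$-Lipschitz function that vanishes outside $\Lambda_1+j$ and satisfies $\chi_{B(z_j,\delta)}\le q_j\le K$. Let $\omega_j\in[-K,K]$ be independent random variables with densities bounded by $K$. Set
$$H_{\omega,L}=H_L+\sum_{j\in J_L}\omega_jq_j .$$
The $q_j$ need not cover the cube, and need not be translates of each other.

**Theorem 2.8 (Wegner estimate).** Let $\mathcal V$ be admissible. There is $C=C(\mathcal V,\delta,K)$ such that for all $L$, all $V\in\mathcal V$, all $E$ and all intervals $I\subset(-\infty,E]$,
$$\mathbb E\operatorname{Tr}\chi_I(H_{\omega,L})\le C(1+|E|)^{d/2}\,|I|\,L^d .$$

For such models, [Kl] and (1.1) give constants that grow exponentially in a power of $E$.

### 2.3 Application to control theory

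**Theorem 2.9.** Let $\mathcal V$ be admissible and $T>0$. There is $C_T=C_T(\mathcal V,R,\delta)$ such that for every $X$, every $V\in\mathcal V$ defined on $X$, every $(R,\delta)$-dense $W$ and every $f\in L^2(X)$,
$$\|f\|^2\le C_T\int_0^T\|e^{-itH}f\|_W^2\,dt. \tag{2.1}$$
For $V=0$ and $T\le R^2$ one can take $C_T=T^{-1}e^{N\kappa R^2/T}$ with $N=N(d)$.

By the usual duality, the equation $i\partial_tu=Hu+\chi_Wh$ can then be steered from any $u_0\in L^2$ to any $u_1\in L^2$ in time $T$, with $\|h\|_{L^2}\le C_T^{1/2}(\|u_0\|+\|u_1\|)$. The order $1/T$ in the exponent is optimal [Mi].

Every non-empty open subset of a torus is $(R,\delta)$-dense for suitable $R$ and $\delta$. Thus Theorem 2.9 contains the theorem of Jaffard and Komornik, with an explicit constant. It also contains the case of smooth potentials in [BZ, AM]; for periodic sets, [BBZ, AM] allow rougher potentials.

For uniformly continuous weights we obtain a characterization.

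**Corollary 2.10.** Let $X=\mathbb R^d$, let $V$ belong to an admissible family, and let $\gamma\ge0$ be bounded and uniformly continuous. The following are equivalent.

1. For some $T>0$ there is $C$ with $\|f\|^2\le C\int_0^T\|\gamma^{1/2}e^{-itH}f\|^2dt$ for all $f$.
2. Such a $C$ exists for every $T>0$.
3. $\inf_x\int_{B(x,R)}\gamma>0$ for some $R$.

**Corollary 2.11.** Let $0\le\gamma\in L^\infty(\mathbb R^d)$ be bounded below by a positive constant on an $(R,\delta)$-dense set. Then solutions of $\partial_t^2u+\gamma\,\partial_tu-\Delta u+u=0$ satisfy
$$\|(u,\partial_tu)(t)\|_{H^1\times L^2}\le C(1+t)^{-1/2}\|(u,\partial_tu)(0)\|_{H^2\times H^1}.$$

Under this geometric hypothesis Burq and Joly [BJ] obtained logarithmic decay. Wunsch [W] obtained the rate $t^{-1/2}$ for periodic damping.

## 3 Proof of the unique continuation and observability estimates

### 3.1 A common generalization

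**Proposition 3.1.** Let $W$ be $(R,\delta)$-dense, let $Q$ be a self-adjoint operator on $L^2(X)$ with $\|Q\|\le w$, and put $u(t)=e^{-itH}e^{-itQ}f$.

(i) If $V=0$ and $0<T\le R^2$, then, with $N=N(d)$,
$$\|f\|^2\le e^{N\kappa(R^2/T+wT)}\,\frac1T\int_0^T\|u(t)\|_W^2\,dt .$$

(ii) If $V\in\mathcal V$ with $\mathcal V$ admissible, and $T>0$, then $\|f\|^2\le C\int_0^T\|u(t)\|_W^2\,dt$ with $C=C(\mathcal V,R,\delta,T,w)$.

*Proof of Theorems 2.2, 2.4 and 2.9.* Theorem 2.9 is the case $Q=0$. For $f\in\operatorname{Ran}\chi_{[E,E+w]}(H)$ take $Q=(E-H)\chi_{[E,E+w]}(H)$. Then $u(t)=e^{-itE}f$, so (ii) gives Theorem 2.4. Part (i) with $T=R^2/(1+R\sqrt w)$ gives Theorem 2.2, after doubling $N$. ∎

*Proof of Corollary 2.5.* Extend functions periodically, or by odd (Dirichlet) or even (Neumann) reflections. This maps spectral subspaces of $H_L$ into the corresponding spectral subspaces on a torus of side $L$ or $2L$. Every point of $\overline{\Lambda_L}$ is within sup-distance $1$ of some $j\in J_L$. Hence the extension of $W_\delta(L)$ is $(2\sqrt d,\delta)$-dense. ∎

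### 3.2 Averaging over phase space

Let $\mathcal L=-\Delta+|x|^2$ on $\mathbb R^d$. For $k\in\mathbb Z$ let $\Sigma^k$ be the space of tempered distributions for which $\|g\|_{(k)}=\|\mathcal L^{k/2}g\|_{L^2}$ is finite. For $k\ge0$ this norm is equivalent to $\sum_{|\alpha|+|\beta|\le k}\|x^\alpha\partial^\beta g\|_{L^2}$, and $\Sigma^{-k}$ is the dual of $\Sigma^k$. The embeddings $\Sigma^k\subset\Sigma^{k-1}$ are compact.

By the Leibniz rule and duality, multiplication by a function in $C_b^\infty$ is bounded on each $\Sigma^k$. The same argument on the Fourier side shows that $e^{z\Delta}$ is bounded on $\Sigma^k$, locally uniformly in $\operatorname{Re}z\ge0$. It is strongly continuous there, and holomorphic in $\operatorname{Re}z>0$.

Let $I$ be a compact interval, and let $U$ have all its $x$-derivatives in $L^\infty(\mathbb R^d\times I)$. Iterating Duhamel's formula shows that
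$$i\partial_tv=-\Delta v+U(x,t)v \tag{3.1}$$
is well posed in both time directions in $C(I;\Sigma^k)$, and likewise in $C(I;H^k)$. The bounds depend only on $k$, $|I|$ and bounds for finitely many $x$-derivatives of $U$.

For $p=(y,\xi)\in X\times\mathbb R^d$ put $(\tau_pg)(x)=e^{-i\xi\cdot x}g(x+y)$. Fix $m=d+1$. Functions in $L^2(X)$ belong to $\Sigma^{-m}$, also when $X$ is a torus.

**Lemma 3.2.** For $g\in L^2(X)$, a Schwartz function $h$, and $k\ge m$,
$$\int|\langle\tau_pg,h\rangle|^2dp=(2\pi)^d\|h\|_{L^2}^2\|g\|^2,\qquad \int\|\tau_pg\|_{(-k)}^2\,dp=c_k\|g\|^2,$$
where $c_k\in(0,\infty)$ depends only on $d$ and $k$.

*Proof.* By Plancherel's theorem, the integral of $|\langle\tau_pg,h\rangle|^2$ over $\xi$ equals $(2\pi)^d\int|g(x+y)h(x)|^2dx$. Integrating over $y$ gives the first identity. Apply it to the Hermite functions and sum with the weights $(2|\alpha|+d)^{-k}$, which are summable since $k>d$. ∎

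If $v$ solves (3.1), then the Galilean transform
$$e^{-i|\xi|^2t}\,\tau_{(y+2t\xi,\xi)}v(t) \tag{3.2}$$
solves (3.1) with the potential $U(x+y+2t\xi,t)$.

In the situation of Proposition 3.1, let $u_p$ be the transform (3.2) of $u$, and put
$$f_j=\tau_pQ^jf,\qquad \rho=2w+1,\qquad M^2=\sum_{j\ge0}\rho^{-2j}\|f_j\|_{(-m)}^2 .$$
Then
$$u_p(t)=\sum_{j\ge0}\frac{(-it)^j}{j!}\,v_j(t), \tag{3.3}$$
where $v_j$ solves (3.1) with the potential $V(x+y+2t\xi)$ and $v_j(0)=f_j$.

The map $(y,\xi)\mapsto(y+2t\xi,\xi)$ preserves the measure on $X\times\mathbb R^d$. Hence Lemma 3.2 gives, for every bounded function $a$ on $X$,
$$\int M^2\,dp\le2c_m\|f\|^2,\qquad \int\|a(\cdot+y+2t\xi)\,u_p(t)\|_{(-m)}^2\,dp=c_m\|a\,u(t)\|^2 . \tag{3.4}$$

### 3.3 Proof of Proposition 3.1 (i)

By scaling we may assume $R=1$, so that $\delta\le1/2$ and $T\le1$. Put $A=1/T+wT\ge1$, and note that $\rho T\le2A$. In this subsection $C$, $b$ and $c$ denote positive constants depending only on $d$. Let $G_s(x)=(4\pi s)^{-d/2}e^{-x\cdot x/4s}$ be the heat kernel.

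Fix $p$ with $0<M<\infty$, and put
$$W_t=W-y-2t\xi,\qquad O^2=\frac1T\int_0^T\|\chi_{W_t}u_p(t)\|_{(-m)}^2\,dt .$$
For a parameter $0<s\le\delta^2$, to be chosen independently of $p$, define
$$\Phi(z)=\sum_{j\ge0}\frac{(-z)^j}{j!}e^{z\Delta}f_j,\qquad \Psi(z,x)=\big(e^{s\Delta}\Phi(z)\big)(x).$$
These functions are continuous in $z$ on $D=\{|z|\le2T,\ \operatorname{Re}z\ge0\}$ and holomorphic in its interior. Moreover,
$$\Phi(it)=u_p(t),\qquad \Psi(T,\cdot)=G_{s+T}*\tau_pe^{-TQ}f .$$

Since $\|f_j\|_{(-m)}\le\rho^jM$, the $\Sigma^{-m}$ norms of $\tau_pe^{-TQ}f$ and of $\Phi(z)$, $z\in D$, are at most $M_1:=e^{CA}M$. In particular,
$$|\Psi(z,x)|\le Cs^{-b}M_1\qquad(z\in D,\ x\in\mathbb R^d,\ |x|\le2). \tag{3.5}$$

*Step 1: a fixed ball is observed for many times.* Each $W_t$ contains a $\delta$-ball lying in $B(0,1)$. Choose a $\delta/4$-net of $B(0,1)$ with at most $C\delta^{-d}$ points. For one net point $x_0$, the closed set
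$$\{t\in[0,T]:B(x_0,3\delta/4)\subset W_t\}$$
has measure at least $c\delta^dT$. By Chebyshev's inequality it has a subset $S$, with $|S|\ge c\delta^dT/2$, on which $\|\chi_{W_t}u_p(t)\|_{(-m)}\le C\delta^{-d/2}O$.

Take $\varphi\in C_c^\infty(B(x_0,3\delta/4))$ with $\varphi=1$ on $B(x_0,\delta/2)$ and $|\partial^\alpha\varphi|\le C_\alpha\delta^{-|\alpha|}$. For $|x-x_0|\le\delta/4$ we have, since $s\le\delta^2$,
$$\|\varphi\,G_s(x-\cdot)\|_{(m)}\le Cs^{-b},\qquad \|(1-\varphi)G_s(x-\cdot)\|_{(m)}\le Cs^{-b}e^{-\delta^2/128s}.$$
For $t\in S$ the function $\varphi\,G_s(x-\cdot)$ is supported in $W_t$. After enlarging $b$, we obtain for these $x$ and $t$
$$|\Psi(it,x)|\le Cs^{-b}M_1\,\varepsilon,\qquad \varepsilon:=O/M_1+e^{-\delta^2/128s}. \tag{3.6}$$

*Step 2: continuation in time.* The Poisson kernel of $D$ with pole at $z=T$ is at least $c/T$ on the segment $i[0,T]$. Hence $iS$ has harmonic measure at least $\theta_1:=c\delta^d$. By (3.5), (3.6) and the two-constants theorem,
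$$|\Psi(T,x)|\le Cs^{-b}M_1\,\varepsilon^{\theta_1}\qquad(|x-x_0|\le\delta/4). \tag{3.7}$$

*Step 3: continuation in space.* The function $\Psi(T,\cdot)$ is entire. For complex $x$ with $|x|\le9$ we have $\|G_{s+T}(x-\cdot)\|_{(m)}\le e^{C/T}$, and therefore $|\Psi(T,x)|\le e^{C/T}M_1$.

Choose a unit vector $e$ with $x_0+|x_0|e=0$. Consider $\zeta\mapsto\Psi(T,x_0+\zeta e)$ on the disc $|\zeta|\le8$. It satisfies (3.7) on the slit $[-r,r]$, where $r=\delta/4$.

Define $Z(\zeta)$ by $Z+1/Z=2\zeta/r$ and $|Z|\ge1$. The function $\log|Z|$ is harmonic off the slit and vanishes on it. It is at least $\log(8/r)$ for $|\zeta|=8$, and at most $\log(3/r)$ for $|\zeta|\le1$. So the harmonic measure of the slit, seen from $\zeta=|x_0|$, is at least
$$\theta_2:=\frac{\log(8/3)}{\log(32/\delta)} .$$
With $\theta=\theta_1\theta_2$ we conclude that
$$|\Psi(T,0)|\le e^{C/T}(Cs^{-b})^{\theta_2}\,\varepsilon^\theta M_1 .$$

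*Step 4: averaging.* Let $K\ge1$ and choose $s=\delta^2\theta/(128KA)$. Then $s^{-1}\le CKA\,\delta^{-d-3}$ and $\delta^{-\theta_2}\le3$, so $(Cs^{-b})^{\theta_2}\le C(KA)^b$.

For $x\ge0$ we have $x^\theta\le e^{-KA}+e^{KA/\theta}x$. Hence $\varepsilon^\theta\le2e^{-KA}+e^{KA/\theta}O/M_1$, and
$$|\langle\tau_pe^{-TQ}f,G_{s+T}\rangle|=|\Psi(T,0)|\le K^be^{CA}\big(e^{-KA}M+e^{KA/\theta}O\big).$$
This inequality no longer involves $x_0$ or $S$, and it is trivial if $M=0$.

Square it and integrate over $p$. By Lemma 3.2, the left side yields at least $c\|e^{-TQ}f\|^2\ge ce^{-2A}\|f\|^2$. With (3.4) we get
$$\|f\|^2\le K^{2b}e^{CA}\Big(e^{-2KA}\|f\|^2+e^{2KA/\theta}\,\frac1T\int_0^T\|u(t)\|_W^2\,dt\Big).$$
Since $A\ge1$, we can choose $K=K(d)$ so that the first term on the right is at most $\|f\|^2/2$. Finally, $1/\theta\le C\kappa$. This proves (i). ∎

### 3.4 Uniqueness for the limit equations

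**Lemma 3.3.** Let $U$ be real, with all its $x$-derivatives in $L^\infty(\mathbb R^d\times I)$, and let $v\in C(I;\Sigma^{-k})$ solve (3.1).

(a) Suppose that $U(x,t)=U_0(x+2t\zeta)$ for some $\zeta\in\mathbb R^d$. If $v$ vanishes on a non-empty open subset of $\mathbb R^d\times I$, then $v=0$.

(b) The same conclusion holds if $U(\cdot,t)$ satisfies the bounds in (C) for almost every $t$.

(c) Suppose that $d=2$ and that $U$ does not depend on $x_2$. Let $J_-$ and $J_+$ be disjoint bounded open intervals, and let $J$ be the convex hull of their union. If $v$ vanishes on $(J_-\cup J_+)\times\mathbb R\times I$, then it vanishes on $J\times\mathbb R\times I'$ for every compact interval $I'$ in the interior of $I$.

*Proof of (a).* By (3.2) we may assume $\zeta=0$. Then $v(t)=e^{-itH_0}g$, with $H_0=-\Delta+U_0$ and $g\in\Sigma^{-k}$, and $v$ vanishes on a cylinder $B\times I'$.

The Duhamel series defines $e^{-zH_0}g\in\Sigma^{-k}$, continuously for $\operatorname{Re}z\ge0$ and holomorphically for $\operatorname{Re}z>0$. For $\phi\in C_c^\infty(B)$, the function $\langle e^{-zH_0}g,\phi\rangle$ vanishes on the boundary segment $iI'$. By Schwarz reflection it vanishes identically.

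Thus $h(s)=e^{-sH_0}g$ solves $\partial_sh=\Delta h-U_0h$ and vanishes on $B\times(0,\infty)$. It is smooth for $s>0$ by hypoellipticity. A smooth solution of a heat equation with bounded potential that vanishes on $B\times(0,\infty)$ vanishes on $\mathbb R^d\times(0,\infty)$ [SS]. Letting $s\to0$ gives $g=0$.

*Proof of (b).* After a translation, and after shrinking $I$, the solution vanishes on $B(0,r)\times I$. Let $t_0$ be an interior point of $I$. Suppose that $v(t_0)\ne0$, and let $x_0$ be a point of minimal norm in its support.

We use two facts about the analytic wave front set $WF_A$.

- If a real analytic function $F$ attains its maximum over $\operatorname{supp}g$ at $x_0$, and $dF(x_0)\neq0$, then $(x_0,\pm dF(x_0))\in WF_A(g)$ [H, Theorem 8.5.6].
- Put $h_0(x)=e^{i\lambda\eta\cdot(x-y)-\lambda(x-y)\cdot(x-y)/2}$. If $g$ is tempered and $|\langle g,h_0\rangle|\le Ce^{-c\lambda}$ for all large $\lambda$ and all $(y,\eta)$ near $(x_0,\xi_0)$, where $\xi_0\neq0$, then $(x_0,\xi_0)\notin WF_A(g)$ [H, Theorem 9.6.3].

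The first fact gives $(x_0,-x_0)\in WF_A(v(t_0))$. We contradict this by verifying the hypothesis of the second for all $(y,\eta)$ near $(x_0,-x_0)$ with $|y+\eta|<r/4$.

Let $h$ solve (3.1) with $h(t_0)=h_0$, and put $t_1=t_0+1/(2\lambda)$. For $\vartheta\in\mathbb R^d$, (3.2) shows that $e^{i\vartheta\cdot x}h(t_1)$ is the value at time $t_1$ of the solution whose potential and data at time $t_0$ are
$$U(x+2(t_1-t)\vartheta,t)\qquad\text{and}\qquad e^{i\vartheta\cdot x+i\vartheta\cdot\vartheta/2\lambda}\,h_0(x+\vartheta/\lambda).$$

The functions $U(\cdot,t)$ extend boundedly and holomorphically to a fixed strip. By the Duhamel series, the solution just described is therefore an $L^2$-valued holomorphic function of $\vartheta$ for $|\operatorname{Im}\vartheta|<\sigma\lambda$, with some $\sigma>0$. Testing against $C_c^\infty$ shows that the identity persists for these $\vartheta$.

Take $\vartheta=-i\alpha$ with $\alpha\in\mathbb R^d$ and $|\alpha|=\epsilon\lambda$, where $\epsilon<\sigma$. The modulus of the data is
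$$\exp\Big(\alpha\cdot(x+\eta)-\frac\lambda2|x-y|^2+\frac{|\alpha|^2}{2\lambda}\Big).$$
Hence
$$\|e^{\alpha\cdot(x-y-\eta)}h(t_1)\|_{L^2}\le Ce^{\epsilon^2\lambda}.$$
Let $\alpha$ run through the $2d$ coordinate directions, and take $\epsilon<r/(8\sqrt d)$. This gives $\|h(t_1)\|_{L^2(|x|\ge r/2)}\le Ce^{-c\lambda}$.

Choose $\varphi\in C_c^\infty(B(0,r))$ equal to $1$ on $B(0,r/2)$. The norm $\|h(t_1)\|_{(2k)}$ grows at most polynomially in $\lambda$, so interpolation gives $\|(1-\varphi)h(t_1)\|_{(k)}\le Ce^{-c'\lambda}$. Since $U$ is real, $\langle v(t),h(t)\rangle$ is constant in $t$. Therefore
$$|\langle v(t_0),h_0\rangle|=|\langle v(t_1),(1-\varphi)h(t_1)\rangle|\le Ce^{-c'\lambda},$$
which is the desired contradiction. Thus $v(t_0)=0$, and $v=0$ by well-posedness.

*Proof of (c).* Let $\psi$ be a Schwartz function on $\mathbb R$. Pair $v(t)$ in the variable $x_2$ with $e^{it\partial^2}\psi$. Multiply the result by a function in $C_c^\infty(J)$ that equals $1$ on the gap between $J_-$ and $J_+$ and has derivative supported in $J_-\cup J_+$. We obtain a solution $q$ of the one-dimensional equation (3.1), supported in $|x|<\ell_0$ for some $\ell_0$. Since $\psi$ is arbitrary, it suffices to show that $q=0$ on $I'$.

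We first show that $q$ is smooth in $x$. Suppose that $q\in C(I;H^n)$, which is true for some $n\in\mathbb Z$. Fix $t_0\in I$ and put $D=-i\partial_x$. The distribution $\tilde q=(x-2(t-t_0)D)q$ solves (3.1) with the additional source $-2(t-t_0)(DU)q\in L^\infty(I;H^n)$, and $\tilde q(t_0)=xq(t_0)\in H^n$. Hence $\tilde q\in C(I;H^n)$. As $t_0$ is arbitrary, $q\in C(I;H^{n+1})$. By induction $q\in C(I;H^n)$ for all $n$, and $\partial_tq\in L^\infty(I;H^n)$.

We finish with a Carleman estimate as in [EKPV]. Let $\gamma(t)\ge\ell_0+1$ be smooth, and put $Y=x+\gamma(t)$ and $\phi=\mu Y^2$. Write $e^\phi(i\partial_t+\partial_x^2)e^{-\phi}=\mathcal S+\mathcal A$, where
$$\mathcal S=i\partial_t+\partial_x^2+\phi_x^2,\qquad \mathcal A=-2\phi_x\partial_x-\phi_{xx}-i\phi_t$$
are symmetric and skew-symmetric, respectively. A direct computation gives
$$[\mathcal S,\mathcal A]=8\mu(D+\gamma'/2)^2+32\mu^3Y^2+2\mu Y\gamma'' .$$
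Since $Y\ge1$ for $|x|\le\ell_0$, it follows for large $\mu$ that
$$\mu^3\|e^\phi g\|_{L^2}^2\le\|e^\phi(i\partial_t+\partial_x^2)g\|_{L^2}^2$$
for all $g$ with compact support in $(-\ell_0,\ell_0)\times\operatorname{int}I$.

By density we may take $g=\beta(t)q$, where $\beta\in C_c^\infty(\operatorname{int}I)$ equals $1$ near $I'$. Choose $\gamma=\ell_0+1$ on $\operatorname{supp}\beta'$ and $\gamma=3\ell_0+2$ on $I'$. Absorbing the term containing $U$, we obtain
$$e^{\mu(2\ell_0+2)^2}\|q\|_{L^2(\mathbb R\times I')}\le Ce^{\mu(2\ell_0+1)^2}.$$
Letting $\mu\to\infty$ gives $q=0$ on $I'$. ∎

### 3.5 Proof of Proposition 3.1 (ii)

Let $a_W$ be the convolution of the indicator function of $\{x:\operatorname{dist}(x,W^c)\ge\delta/2\}$ with a fixed non-negative mollifier supported in $B(0,\delta/4)$. Then $0\le a_W\le\chi_W$, and the derivatives of $a_W$ are bounded in terms of $d$ and $\delta$. Moreover,
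$$\int_{B(x,R)}a_W\ge|B(0,\delta/4)|\qquad\text{for all }x. \tag{3.8}$$

**Lemma 3.4.** For every $\eta>0$ there is $C_\eta=C_\eta(\mathcal V,R,\delta,T,w)$ with the following property. Let $V\in\mathcal V$, let $W$ be $(R,\delta)$-dense, and let $y,\xi\in\mathbb R^d$. Let $(f_j)$ be any sequence with $M^2=\sum_j\rho^{-2j}\|f_j\|_{(-m)}^2<\infty$, and define $u_p$ by (3.3). Then
$$\|f_0\|_{(-m-1)}^2\le\eta M^2+C_\eta\int_0^T\|a_W(\cdot+y+2t\xi)\,u_p(t)\|_{(-m)}^2\,dt .$$

The lemma implies (ii). Integrating over $p$ and using Lemma 3.2 and (3.4), we get
$$c_{m+1}\|f\|^2\le2\eta c_m\|f\|^2+C_\eta c_m\int_0^T\|u(t)\|_W^2\,dt ,$$
and we choose $\eta=c_{m+1}/(4c_m)$.

*Proof of Lemma 3.4.* Suppose that the assertion fails for some $\eta$. Then there are data $V_n,W_n,y_n,\xi_n,(f_{j,n})$ with $M_n=1$ and $\|f_{0,n}\|_{(-m-1)}^2\ge\eta$, such that $a_nu_n\to0$ in $L^2(0,T;\Sigma^{-m})$. Here
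$$a_n=a_{W_n}(x+y_n+2t\xi_n),\qquad U_n=V_n(x+y_n+2t\xi_n),$$
and $u_n$ is built by (3.3) from the solutions $v_{j,n}$ with potential $U_n$. We pass to subsequences without comment.

*Step 1: passage to the limit.* We may assume that $U_n\to U$ and $a_n\to a$ weak-$*$ in $L^\infty$, together with all $x$-derivatives.

The solutions satisfy $\|v_{j,n}(t)\|_{(-m)}+\|\partial_tv_{j,n}(t)\|_{(-m-2)}\le C\rho^j$. By the Arzelà–Ascoli theorem, $v_{j,n}\to v_j$ in $C([0,T];\Sigma^{-m-1})$ for every $j$, and $v_0(0)\neq0$.

For a test function $\phi$, the products $U_n\phi$ and $a_n\phi$ converge weakly in $L^2(0,T;\Sigma^{m+1})$. Hence each $v_j$ solves (3.1) with the potential $U$, and
$$a\,u_\infty=0,\qquad u_\infty=\sum_{j\ge0}\frac{(-it)^j}{j!}v_j .$$

*Step 2: $v_0$ vanishes on a cylinder.* Fix $x_*\in\mathbb R^d$ and a compact interval $I\subset[0,T]$. For almost every $t$, the function $a(\cdot,t)$ satisfies (3.8) at $x_*$ and has a fixed Lipschitz constant. It is therefore positive on one of finitely many balls $B_1,\dots,B_l\subset B(x_*,R+1)$, chosen independently of $t$.

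The sets $\{t\in I:u_\infty(t)=0\text{ on }B_i\}$ are closed and cover almost all of $I$. So they cover $I$, and one of them contains an interval $I'$. Thus $u_\infty$ vanishes on $B_i\times I'$.

The operator $P=i\partial_t+\Delta-U$ is local, and $P^nu_\infty=\sum_j(-it)^jv_{j+n}/j!$. Consequently
$$v_0=\sum_{n\ge0}\frac{(it)^n}{n!}P^nu_\infty$$
also vanishes on $B_i\times I'$. If $a$ does not depend on $x_2$ and $d=2$, the same argument applies with strips $J_i\times\mathbb R$ in place of the balls.

*Step 3: $v_0=0$.* This will contradict Step 1.

In case (C), the limit $U$ inherits the bounds on the derivatives, and Lemma 3.3 (b) applies.

In case (B), let $\Gamma$ be the countable set of frequencies of a sequence of trigonometric polynomials converging uniformly to $V$. We may assume that, for each $\nu\in\Gamma$, the sequence $e^{i\nu\cdot y_n}$ converges and $\nu\cdot\xi_n$ converges in $[-\infty,\infty]$. Let $Y$ be the linear span of those $\nu$ for which the latter limit is finite. The orthogonal projections of $\xi_n$ onto $Y$ converge to some $\zeta$.

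The weak-$*$ limit of $e^{i\nu\cdot(x+y_n+2t\xi_n)}$ is a multiple of $e^{i\nu\cdot(x+2t\zeta)}$ if $\nu\in Y$, and is zero otherwise. By uniform approximation, $(\partial_t-2\zeta\cdot\nabla)U=0$. So Lemma 3.3 (a) applies.

In case (A), we use that $\partial_t-2\xi_n\cdot\nabla$ annihilates $U_n$ and $a_n$. If $\xi_n\to\zeta$, then $(\partial_t-2\zeta\cdot\nabla)U=0$, and Lemma 3.3 (a) applies again.

Otherwise $|\xi_n|\to\infty$, and after a rotation $\xi_n/|\xi_n|\to(0,1)$. Dividing by $|\xi_n|$ shows that $U$ and $a$ do not depend on $x_2$. Given $n\in\mathbb N$ and an interval $I$, we apply Step 2 twice. This yields a subinterval on which $v_0$ vanishes in one strip to the left of $x_1=-n$ and in one strip to the right of $x_1=n$. By Lemma 3.3 (c), $v_0$ vanishes on $[-n,n]\times\mathbb R\times I_n$ for a compact interval $I_n\subset I$ of positive length.

Choosing these intervals nested, we find a time $t_*$ with $v_0(t_*)=0$. Hence $v_0=0$. ∎

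## 4 Proof of eigenvalue lifting and Wegner estimate

Split $f$ in the domain of $H_L$ into its spectral component in $[E-1,E+1]$ and a remainder. The remainder has norm at most $\|(H_L-E)f\|$. Thus Corollary 2.5 gives
$$\|f\|\le C_0\big(\|f\|_{W_\delta(L)}+\|(H_L-E)f\|\big), \tag{4.1}$$
with $C_0$ independent of $E$ and $L$.

*Proof of Corollary 2.7.* Write $W=W_\delta(L)$. By the min-max principle it suffices to treat $V'=\alpha\chi_W$. For $s\ge0$, a normalized eigenfunction $\psi$ of $H_L+s\chi_W$ satisfies $1\le C_0(1+s)\|\psi\|_W$, by (4.1).

The function $s\mapsto\lambda_i(H_L+s\chi_W)$ is Lipschitz. By analytic perturbation theory, its derivative equals $\|\psi\|_W^2$ for such a $\psi$, for almost every $s$. Integrating $C_0^{-2}(1+s)^{-2}$ over $[0,\alpha]$ gives the claim. ∎

*Proof of Theorem 2.8.* Let $\psi$ be a normalized eigenfunction of $H_{\omega,L}$ with eigenvalue at most $E$. The $q_j$ live in disjoint cells, so (4.1) gives $1\le C\sum_j\|q_j\psi\|^2$. Also $q_j\psi\in H_0^1(\Lambda_1+j)$, and $\sum_j\|\nabla(q_j\psi)\|^2\le C(1+|E|)$.

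Let $e_{j,1},\dots,e_{j,n_0}$ be orthonormal Dirichlet eigenfunctions of $\Lambda_1+j$ for the eigenvalues at most $\mu$. Then $n_0\le C\mu^{d/2}$, and
$$\|q_j\psi\|^2\le\sum_{n\le n_0}|\langle\psi,q_je_{j,n}\rangle|^2+\mu^{-1}\|\nabla(q_j\psi)\|^2 .$$
Take $\mu$ to be a large multiple of $1+|E|$, so that the gradient terms can be absorbed. Summing over the eigenfunctions with eigenvalue in $I$, we get
$$\operatorname{Tr}\chi_I(H_{\omega,L})\le C\sum_{j\in J_L}\sum_{n\le n_0}\langle q_je_{j,n},\chi_I(H_{\omega,L})\,q_je_{j,n}\rangle .$$

We use spectral averaging [CH]: for self-adjoint $H'$, bounded $q\ge0$, and a random variable $\omega$ with compactly supported density bounded by $K$,
$$\mathbb E\,\langle q^{1/2}\phi,\chi_I(H'+\omega q)\,q^{1/2}\phi\rangle\le CK|I|\,\|\phi\|^2 .$$
Apply this in the variable $\omega_j$ with $\phi=q_j^{1/2}e_{j,n}$. Each of the at most $n_0L^d$ terms then has expectation at most $C|I|$. ∎

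## 5 Proof of the applications to control

*Proof of Corollary 2.10.* Under 3, uniform continuity shows that $\{\gamma>c\}$ is $(R+1,\delta)$-dense for some $c,\delta>0$. So 2 follows from Theorem 2.9, and 2 trivially implies 1.

If 3 fails, there are points $x_n$ with $\sup_{B(x_n,n)}\gamma\to0$. Let $f_n$ be a fixed Gaussian translated to $x_n$. The $\Sigma^1$ bounds for (3.1) show that the mass of $e^{-itH}f_n$ outside $B(x_n,n)$ is $O(n^{-2})$, uniformly for $t\in[0,T]$. Hence 1 fails. ∎

*Proof of Corollary 2.11.* On $H^1\times L^2$ the equation is generated by $\mathcal G=\mathcal G_0-\operatorname{diag}(0,\gamma)$, where $\mathcal G_0(u,v)=(v,\Delta u-u)$ is skew-adjoint. The semigroup is contractive.

Fix $s\in\mathbb R$ and put $\sigma=1+|s|$. Let $\Pi$ be the spectral projection of $-i\mathcal G_0$ onto $[s-1/(2\sigma),s+1/(2\sigma)]$. This interval meets at most one of the two half-lines $(-\infty,-1]$ and $[1,\infty)$ that form the spectrum. So for $(u,v)\in\operatorname{Ran}\Pi$ we have $\|(u,v)\|^2=2\|v\|^2$, and $v$ has spectral support for $-\Delta$ in an interval of length at most $2$. By Theorem 2.2, $\|(u,v)\|\le C\|\gamma^{1/2}v\|$ on $\operatorname{Ran}\Pi$.

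Now let $Z=(u,v)$ be in the domain of $\mathcal G$, and put $F=(is-\mathcal G)Z$. Then
$$\|(1-\Pi)Z\|\le C\sigma\big(\|F\|+\|\gamma^{1/2}v\|\big),\qquad \|\gamma^{1/2}v\|^2=\operatorname{Re}\langle F,Z\rangle .$$
Together with the bound on $\operatorname{Ran}\Pi$, this gives
$$\|Z\|\le C\sigma\big(\|F\|+\|F\|^{1/2}\|Z\|^{1/2}\big),$$
and hence $\|Z\|\le C\sigma^2\|F\|$. The same estimate holds for the adjoint. So $i\mathbb R$ lies in the resolvent set, and $\|(is-\mathcal G)^{-1}\|\le C(1+|s|)^2$.

For a bounded semigroup on a Hilbert space, this implies $\|e^{t\mathcal G}\mathcal G^{-1}\|=O(t^{-1/2})$ [BT, Theorem 2.4]. ∎

## Appendix A. Proof of Theorem 2.6

The idea is to send two beams through perpendicular corridors between the balls. A potential oscillating at the wavelength lets each beam cancel the transversal dispersion of the other. All functions below depend only on $x_1$ and $x_2$, apart from the cutoffs in the last step.

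Let $\phi$ be real, smooth and $1$-periodic, supported in $(\delta,1-\delta)+\mathbb Z$, with $\int_0^1\phi^2=1$. Put $\beta=\int_0^1\phi\phi''$ and
$$a(x_1,x_2)=\phi(x_1)\phi''(x_2)+\phi''(x_1)\phi(x_2)-\beta\,\phi(x_1)\phi(x_2).$$
The function $g(x_1,x_2)=a\,\phi(x_1)-\phi''(x_2)$ has mean zero in $x_1$. So $g=\partial_1G$ with $G$ smooth and periodic. For $k\in2\pi\mathbb N$ define
$$V_k=2a\cos\big(k(x_1-x_2)\big),\qquad u_k=e^{ikx_1}\phi(x_2)+e^{ikx_2}\phi(x_1).$$
Then $u_k$ vanishes on $W$, and $\|u_k\|^2\to2$ on the unit torus. Since $a$ is symmetric,
$$(-\Delta+V_k-k^2)u_k=e^{ikx_1}g(x_1,x_2)+e^{ikx_2}g(x_2,x_1)+b_k,$$
where
$$b_k=a\,\big(e^{ik(2x_1-x_2)}\phi(x_2)+e^{ik(2x_2-x_1)}\phi(x_1)\big).$$

These terms are removed by the corrector
$$r_k=\frac{e^{ikx_1}G(x_1,x_2)+e^{ikx_2}G(x_2,x_1)}{2ik}-\frac{b_k}{4k^2}.$$
Indeed,
$$(-\Delta-k^2)(e^{ikx_1}G)=-2ik\,e^{ikx_1}g+O(1),\qquad (-\Delta-k^2)b_k=4k^2b_k+O(k).$$
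Therefore $F_k=u_k+r_k$ satisfies
$$\|(-\Delta+V_k-k^2)F_k\|+\|F_k\|_W\le Ck^{-1},\qquad \|F_k\|^2\to2 .$$
The spectral component of $F_k$ in $[k^2-w,k^2+w]$ differs from $F_k$ by at most $C/(wk)$ in norm. This proves part 1.

For part 2, choose disjoint cubes $Q_k\subset\mathbb R^d$ with integer vertices and side comparable to $k^2$. Let $V=V_k$ on $Q_k$ and $V=0$ elsewhere. Multiply $F_k$ by a cutoff adapted to $Q_k$, whose gradient is $O(k^{-2})$. Since $\nabla F_k=O(k)$, the normalized products $\tilde F_k$ satisfy
$$\|(H-k^2)\tilde F_k\|+\|\tilde F_k\|_W\le Ck^{-1}.$$
Their spectral components violate the conclusion of Theorem 2.4. They also violate (2.1), because $\|e^{-itH}\tilde F_k-e^{-itk^2}\tilde F_k\|\le C|t|/k$. ∎
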